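\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}
\newcommand{\R}{\mathbb R}
\renewcommand{\S}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}

\title[The threshold of sign-changing blow-up]{The threshold of sign-changing blow-up for the Yamabe equation in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find an optimal lower bound for the energy at which sign-changing solutions of the Yamabe equation can blow up, in every dimension $n\ge3$ and on every closed manifold admitting positive scalar curvature. When $n\ge10$, a dense set of smooth metrics exhibits blow-up at the lowest conceivable level, that of a Yamabe minimizer plus one bubble. This was known for $n\ge11$ near certain locally conformally flat metrics. When $3\le n\le9$, we show that the threshold is governed by the second Yamabe invariant instead, and that it is again attained on every such manifold.
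\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting and statements of the results}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\ge3$. All metrics in this paper are smooth. We study the equation
\begin{equation}\label{Y}
L_gu:=\Delta_gu+c_n\Scal_gu=|u|^{2^*-2}u\quad\text{in }M,
\end{equation}
where $\Delta_g=-\operatorname{div}_g\nabla$, $c_n=\frac{n-2}{4(n-1)}$ and $2^*=\frac{2n}{n-2}$. We assume that $g$ is of \emph{positive type}, meaning that $L_g$ is coercive. The energy of $u$ is $E(u)=\int_M|u|^{2^*}dv_g$, and a sequence $(u_k)$ \emph{blows up} if $\|u_k\|_\infty\to\infty$. We are concerned with
\[
E_\pm(g):=\inf\big\{\limsup_kE(u_k):\ u_k\text{ are sign-changing solutions of \eqref{Y} that blow up}\big\},
\]
where $\inf\emptyset=+\infty$. We compare this number with the conformal invariants
\[
E_i(g):=\inf_{\hat g\in[g]}\lambda_i(L_{\hat g})^{n/2}\Vol(M,\hat g),\qquad i=1,2,
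\]
where $\lambda_i$ is the $i$-th eigenvalue. Up to normalization, these are the powers $n/2$ of the Yamabe invariant and of the second Yamabe invariant of Ammann--Humbert \cite{AH}. The number $E_1(g)$ is the least energy of a nonzero solution. We denote by $S$ its value on the round sphere, which is the energy of one bubble. One has $E_1(g)<S$ unless $g$ is conformally round \cite{Au,Sc}. We use the following facts from \cite{AH} (see in particular Proposition 2.1 and Theorems 1.4 and 1.6 there):
\begin{itemize}
\item $E_2(g)\ge2E_1(g)$, and sign-changing solutions have energy at least $E_2(g)$;
\item if $E_2(g)<S$, then some sign-changing solution has energy $E_2(g)$;
\item $E_2(g)\le q_1^{n/2}+q_2^{n/2}$ if $q_1,q_2$ are the quotients $\int\varphi L_g\varphi/\|\varphi\|_{2^*}^2$ of two functions with disjoint supports.
\end{itemize}

Premoselli--V\'etois \cite{PV1} observed that $E_\pm(g)\ge S+E_1(g)$. For $n\ge11$, they obtained equality for suitable metrics on the quotients $\S^n/\Gamma$, and more generally near locally conformally flat metrics satisfying a non-degeneracy assumption. For non-round metrics, they proved that the inequality is strict if $n\le9$, and they found a necessary condition for equality if $n=10$. They left open the value of the threshold for $3\le n\le10$.

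Our first result settles dimension $10$ and removes all assumptions on the manifold. We denote the Weyl tensor by $W_g$.

\begin{theorem}\label{Th1}
Let $M$ be a closed connected manifold of dimension $n\ge10$ admitting a metric of positive type. Let $\mathcal B$ be the set of such metrics for which
\[
E_\pm(g)=S+E_1(g).
\]
Then $\mathcal B\neq\emptyset$. More precisely, let $g$ be of positive type.
\begin{enumerate}
\item[(i)] For every $q<\infty$, $g$ is a $W^{2,q}$-limit of metrics in $\mathcal B$.
\item[(ii)] If $n\ge11$, then $g$ is a $C^2$-limit of metrics in $\mathcal B$ if and only if $W_g$ vanishes at some point.
\item[(iii)] If $n\ge11$ and $W_g$ vanishes on a nonempty open set, then $g$ is a $C^\infty$-limit of metrics in $\mathcal B$.
\end{enumerate}
\end{theorem}

In the remaining dimensions, the second invariant takes the place of the first.

\begin{theorem}\label{Th2}
Let $M$ be a closed connected manifold of dimension $3\le n\le9$ admitting a metric of positive type.
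\begin{enumerate}
\item[(i)] Every metric of positive type on $M$ satisfies
\[
E_\pm(g)\ge S+\min\{S,E_2(g)\}.
\]
\item[(ii)] Some such metric satisfies $E_2(g)<S$ and $E_\pm(g)=S+E_2(g)$.
\item[(iii)] If $M=\S^n$, some such metric satisfies $E_2(g)>S$ and $E_\pm(g)=2S$.
\end{enumerate}
\end{theorem}

Thus neither term in the minimum can be dropped. On the round sphere, $E_\pm>2S$ by Weth \cite{We}. It follows that \emph{on any given manifold admitting positive scalar curvature, blow-up at the level $S+E_1(g)$ occurs for some metric if and only if $n\ge10$}. It also follows that each of these manifolds, in each dimension, carries a non-round metric for which the solutions of \eqref{Y} of bounded energy do not form a compact set.

For $n\le24$, the positive solutions of our metrics form a compact set by Khuri--Marques--Schoen \cite{KMS}, granted the positive mass theorem. For these metrics, $E_\pm(g)$ is therefore the invariant denoted by $E(M,[g])$ in \cite{PV1}. We do not compute $E_\pm(g)$ for every individual metric, and we claim (iii) only on the sphere.

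\subsection{Related work and plan of the paper}

The closest earlier result is that of \cite{PV1}. Solutions of the form $u_0-(\text{bubble})$ were constructed for perturbed equations by Robert--V\'etois \cite{RV1}. In dimensions $3$ to $5$, Premoselli--V\'etois \cite{PV2} placed the bubble at a zero of a sign-changing $u_0$, under symmetry assumptions and with a potential that varies along the sequence. In \cite{PV3} they proved that $E_2=S+E_1$ near the round sphere when $n\le10$. To our knowledge, no bounded-energy blow-up for \eqref{Y} with a fixed smooth non-round metric was known for $n\le10$. Positive solutions can blow up when $n\ge25$, as shown by Brendle \cite{Br} and Brendle--Marques \cite{BM}; see Gong--Li--Matos \cite{GLM} for arbitrary manifolds. The idea of superposing infinitely many perturbations of the metric comes from \cite{Br}, which builds on \cite{AM}.

In Section \ref{S2} we prove that least-energy solutions are generically unique and non-degenerate. For positive solutions, compare Anderson \cite{An} and \cite{KMS}; the obstruction is the static equation, as in Corvino \cite{Co}. Section \ref{S3} contains a standard reduction, along the lines of \cite{RV2}. In Section \ref{S4} we treat $n\ge10$. We center the conformal normal coordinates at the moving concentration point, so that the solutions appear as local extrema of the reduced energy.

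For $n\le9$, a bubble can only concentrate near a zero at which the gradient of some auxiliary function also vanishes. In Section \ref{S5} we show how to extract one solution at a time from an increasingly degenerate zero of this kind. The function is a least-energy sign-changing solution in Section \ref{S6}, and a mass in Section \ref{S7}. The lower bounds are proved in Section \ref{S8}.

\section{Regular metrics and a refined version of Theorem \ref{Th1}}\label{S2}

We write $p=2^*-1$, $f(u)=|u|^{p-1}u$ and $V(u,v)=\int_0^1f'(v+t(u-v))\,dt$, so that $f(u)-f(v)=V(u,v)(u-v)$. A solution $u$ is \emph{non-degenerate} if $L_g-f'(u)$ is injective. We denote by $\delta$ the Euclidean metric, by $\Delta$ its Laplacian and by $\Gamma$ the fundamental solution of $\Delta$. We fix a radial cutoff $0\le\chi\le1$, equal to $1$ in $B_1$ and supported in $B_2$.

If $h$ is a trace-free symmetric tensor, the metrics $ge^{th}$ have the same volume form, and the variation formula for the scalar curvature gives
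\begin{equation}\label{var}
\frac{d}{dt}\Big|_{t=0}\int\phi\,L_{ge^{th}}\psi\,dv_g=-\int\langle h,T_g(\phi,\psi)\rangle\,dv_g.
\end{equation}
Here $T_g(\phi,\psi)$ is the trace-free part of
\[
\tfrac12(d\phi\otimes d\psi+d\psi\otimes d\phi)+c_n\big(\phi\psi\Ric_g-\nabla^2(\phi\psi)\big).
\]

\begin{definition}
A metric $g$ of positive type is \emph{$1$-regular} (resp. \emph{$2$-regular}) if $E_1(g)<S$ (resp. $E_2(g)<S$) and the nonzero (resp. sign-changing) solution of least energy is non-degenerate and unique up to sign. We denote this solution by $u_g$, and take it positive in the first case.
\end{definition}

We say that $g_j\to g$ \emph{roughly, with distortion $K\ge1$}, if the following hold: for each $K'>K$ we have $g/K'\le g_j\le K'g$ for large $j$; the functions $\Scal_{g_j}$ are uniformly bounded; and $g_j\to g$, $\Scal_{g_j}\to\Scal_g$ in measure. Convergence in $C^2$ is a special case, with $K=1$.

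\begin{lemma}\label{rough}
Let $g$ be of positive type and let $g_j\to g$ roughly, with distortion $K$. For large $j$:
\begin{enumerate}
\item[(i)] The operators $L_{g_j}$ are uniformly coercive.
\item[(ii)] If $V_j\to V$ boundedly and in measure, and $L_g-V$ is injective, then $\|w\|_\infty\le C\|(L_{g_j}-V_j)w\|_{L^n}$ for all $w$.
\item[(iii)] Solutions $u_j$ for $g_j$ with $\limsup E(u_j)<K^{-n^2/2}S$ subconverge uniformly to a solution for $g$. The limit is nonzero, or sign-changing, if the $u_j$ are.
\item[(iv)] If $g$ is $i$-regular and $E_i(g)<K^{-n^2/2}S$, then $g_j$ is $i$-regular and, with suitable signs, $u_{g_j}\to u_g$ uniformly. In particular $E_i(g_j)\to E_i(g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The coefficients converge in every $L^q$, $q<\infty$. If (i) failed, the normalized first eigenfunctions would subconverge to some $w\ne0$ with $\int wL_gw\le0$. If (ii) failed, the De Giorgi--Nash--Moser estimates would make normalized counterexamples subconverge to a nonzero element of $\ker(L_g-V)$.

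The sharp Sobolev inequality for $g$ \cite{Au} gives, with norms taken for $g_j$,
\[
\|\varphi\|_{2^*}^2\le(K^nS^{-2/n}+\eps)\|\nabla\varphi\|_2^2+C_\eps\|\varphi\|_2^2.
\]
Following \cite{Tr}, test the equation with $|u_j|^{2\beta-2}u_j$ and apply this inequality to $|u_j|^\beta$. Since $K^nS^{-2/n}\limsup E(u_j)^{2/n}<1$, we get a bound in $L^{2^*\beta}$ for $\beta>1$ close to $1$, and then in $C^{0,\alpha}\cap H^1$. Testing with $u_j^\pm$ and using (i) shows that the energy of $u_j^\pm$ is zero or bounded away from zero. This proves (iii).

The maps $u\mapsto u-L_{g_j}^{-1}f(u)$ on $C^0(M)$ tend to $0$ at $u_g$. Their differentials are equicontinuous, and uniformly invertible at $u_g$ by (ii). Hence they have exactly one zero $u_j$ in a fixed small ball about $u_g$. This zero is non-degenerate and tends to $u_g$. By (iii), any nonzero (resp. sign-changing) solution with energy at most $E(u_j)$ is close to $\pm u_g$, and so equals $\pm u_j$.
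\end{proof}

\begin{lemma}\label{generic}
Let $g$ be of positive type with $E_i(g)<S$, and let $O\subset M$ be open and nonempty. Then $g$ is a $C^\infty$-limit of $i$-regular metrics equal to $g$ outside $O$.
\end{lemma}

\begin{proof}
Fix $E_i(g)<e'<e<S$. As $E_i$ is upper semicontinuous, $E_i<e'$ near $g$. Call $(\phi,\psi)$ a \emph{pair} for a metric if $\|\phi\|_\infty=\|\psi\|_\infty=1$ and
\[
L\phi=V(u,-v)\phi,\qquad L\psi=V(u,v)\psi
\]
for some nonzero solutions $u,v$ of energy at most $e$. Up to normalization, this includes $(u+v,u-v)$ for $u\ne\pm v$, and $(u,\psi)$ for $0\neq\psi\in\ker(L-f'(u))$. By Lemma \ref{rough}(iii), pairs for $C^2$-convergent metrics subconverge, in $C^0\cap H^1$, to a pair for the limit.

\emph{Step 1: we may assume that $T_g(\phi,\psi)\not\equiv0$ in $O$ for all pairs.} Take a chart in $O$ and a nonzero, compactly supported, trace-free symmetric tensor $A$ with $A(\nabla x_1,\cdot)=0$. For $m\ge3$, set $g_\eps=g+\eps^{m+1}\cos(x_1/\eps)A$. These metrics are bounded in $C^{m+1}$ and tend to $g$ in $C^m$. Up to a term bounded in $C^m$,
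\begin{equation}\label{ric}
\Ric_{g_\eps}=\tfrac12\eps^{m-1}|dx_1|^2\cos(x_1/\eps)A.
\end{equation}
Thus $\Scal_{g_\eps}$ is bounded in $C^m$.

Suppose that, along a sequence $\eps\to0$, some pairs satisfy $T_{g_\eps}(\phi_\eps,\psi_\eps)=0$ in $O$. Pass to the limit. By unique continuation there is a closed ball on which none of $u,v,\phi,\psi,A$ vanishes. There the potentials are smooth functions of $(u_\eps,v_\eps)$, so Schauder estimates bound $u_\eps,v_\eps,\phi_\eps,\psi_\eps$ in $C^{m+1,1/2}$ on a smaller ball. The equation $T=0$ then bounds the trace-free Ricci tensor in $C^{m-1,1/2}$, contradicting \eqref{ric}.

\emph{Step 2.} By compactness and \eqref{var}, there are trace-free $h_1,\dots,h_l$ supported in $O$ with the following property. If $g_t=g\exp(\sum t_ah_a)$ and $t$ is small, then $\int\phi\,(\nabla_tL_{g_t})\psi\ne0$ for all pairs for $g_t$. So the $C^1$ map $(t,u)\mapsto u-L_{g_t}^{-1}f(u)$ is a submersion at the nonzero solutions of energy less than $e$. These solutions form an $l$-dimensional manifold. By Sard's theorem for its projection to $\R^l$, they are all non-degenerate for almost every $t$.

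Near such a $t$, the nonzero solutions of energy at most $e'$ lie on finitely many non-degenerate $C^1$ branches. If $u\ne\pm v$ lie on two of them, then
\[
\nabla_t\big(E(u)-E(v)\big)=\frac n2\int(u+v)(\nabla_tL_{g_t})(u-v)\ne0.
\]
Their energies are therefore distinct for almost every nearby $t$, and then $g_t$ is $i$-regular.
\end{proof}

Theorem \ref{Th1} will follow from the next criterion, which involves no smallness assumption. The constant $\frac5{567}$ is the one found in \cite{PV1}.

\begin{theorem}\label{Th3}
Let $n\ge10$, let $g$ be of positive type and let $u_0$ be a non-degenerate positive solution of \eqref{Y}. Set
\[
\Omega=\big\{u_0>\tfrac5{567}|W_g|^2\big\}\ \text{ if }n=10,\qquad\Omega=\operatorname{int}(\operatorname{supp}W_g)\ \text{ if }n\ge11.
\]
If $\Omega$ has infinitely many connected components, then there is a blowing-up sequence of sign-changing solutions with $E(u_k)\to S+E(u_0)$. The convergence is from above if $n=10$ and from below if $n\ge11$.
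\end{theorem}

\section{A Lyapunov--Schmidt reduction for families of metrics}\label{S3}

Let $U(y)=\big(1+\frac{|y|^2}{n(n-2)}\big)^{1-n/2}$ and $A_n=\int_{\R^n}U^p$. The functions $Z_0=U+\frac2{n-2}y\cdot\nabla U$ and $Z_j=\partial_jU$ span the kernel of $\Delta-f'(U)$ in $D^{1,2}(\R^n)$ \cite{BE}. With $\theta_j=\chi Z_j$, the matrix $(\int\theta_iZ_j)$ is diagonal and positive.

Let $\cC$ be a compact set of metrics of positive type which agree on an open set $O$, and let $D\Subset O$ be open. Let $\cU$ consist of the metrics which agree with them on $O$ and lie in a small $C^2$-neighborhood of $\cC$. Assume that $u_g$ is a non-degenerate solution depending continuously on $g\in\cU$.

For $\xi\in\overline D$, let $g_\xi=\Lambda_\xi^{p-1}g$ be a smooth family of conformal metrics on $O$ with $\Lambda_\xi(\xi)=1$. In $g_\xi$-normal coordinates at $\xi$, and with $\rho>0$ small and fixed, put
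\[
B=\Lambda_\xi\,\chi(x/\rho)\,\mu^{-\frac{n-2}2}U(x/\mu),\qquad\Theta_j=\mu^{-\frac{n+2}2}\theta_j(x/\mu).
\]
The span of the $\Theta_j$ does not depend on the choice of frame. Let $\mathcal E=L_g(u_g-B)-f(u_g-B)$. Then $\|\mathcal E\|_{2n/(n+2)}\to0$ uniformly as $\mu\to0$. Finally, let $I(u)=\frac12\int uL_gu-\frac1{2^*}E(u)$.

\begin{proposition}\label{LS}
If $\cU$ and $\mu_0$ are small enough, then for $(g,\mu,\xi)\in\cU\times(0,\mu_0]\times\overline D$ there is a unique small $(\phi,\lambda)\in H^1(M)\times\R^{n+1}$ such that $u_{\mu,\xi}=u_g-B+\phi$ satisfies
\[
L_gu_{\mu,\xi}-f(u_{\mu,\xi})=\sum_j\lambda_j\Theta_j,\qquad\int\Theta_j\phi=0\quad(0\le j\le n).
\]
It is continuous in $(g,\mu,\xi)$, of class $C^1$ in $(\mu,\xi)$, and $\|\phi\|_{H^1}+|\lambda|\le C\|\mathcal E\|_{2n/(n+2)}$. Moreover $\lambda=0$ at each interior critical point of
\[
F(\mu,\xi):=I(u_{\mu,\xi})-I(u_g)-S/n.
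\]
\end{proposition}

\begin{proof}
The operator
\[
(\phi,\lambda)\mapsto\Big(L_g\phi-f'(u_g-B)\phi-\sum\lambda_j\Theta_j,\ \big({\textstyle\int}\Theta_j\phi\big)_j\Big)
\]
from $H^1\times\R^{n+1}$ to $H^{-1}\times\R^{n+1}$ is Fredholm of index $0$. If it were not uniformly invertible, there would be $\mu\to0$, $g\to g_*\in\cC$ and unit vectors $(\phi,\lambda)$ whose images tend to $0$. The weak limit of $\phi$ vanishes because $u_{g_*}$ is non-degenerate. The weak limit $\tilde\phi$ of $\mu^{(n-2)/2}\phi(\mu\,\cdot)$ satisfies $\Delta\tilde\phi-f'(U)\tilde\phi=\sum(\lim\lambda_j)\theta_j$ and $\int\theta_j\tilde\phi=0$. Testing with $Z_j$ gives $\lambda\to0$, and then $\tilde\phi=0$. Since $f'(u_g-B)\le C(1+B^{p-1})$, it follows that $f'(u_g-B)\phi\to0$ in $H^{-1}$. Hence $\phi\to0$, a contradiction.

The map $f':L^{2^*}\to L^{n/2}$ is uniformly continuous on bounded sets. The contraction principle and the implicit function theorem thus give $(\phi,\lambda)$ with the stated properties. If $\partial$ is a derivative in $(\mu,\xi)$, then
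\[
\mu\,\partial F=-\sum_j\lambda_j\int\big(\Theta_j\,\mu\partial B+\phi\,\mu\partial\Theta_j\big).
\]
The matrix on the right tends to an invertible diagonal matrix, which proves the last claim.
\end{proof}

The functions $u_{\mu,\xi}$ are $C^2$ by elliptic regularity \cite{Tr}. Suppose that $u_g^+\not\equiv0$. Then, uniformly as $\mu\to0$, they change sign, $\|u_{\mu,\xi}\|_\infty\to\infty$ and $E(u_{\mu,\xi})\to S+E(u_g)$.

We also need an \emph{odd variant}. Let $M=\S^n$ and let $\iota$ be the antipodal map. Assume that $O\cap\iota O=\emptyset$, and consider only \emph{even}, that is $\iota$-invariant, metrics. Take $u_g=0$, and replace $B$ and $\Theta_j$ by $B-B\circ\iota$ and $\Theta_j-\Theta_j\circ\iota$. The construction of $(\phi,\lambda)$ goes through unchanged in the space of odd functions, and now $E(u_{\mu,\xi})\to2S$.

\section{Proof of Theorem \ref{Th1}: local extrema of the reduced energy}\label{S4}

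\subsection{Proof of Theorem \ref{Th3}}

We apply Proposition \ref{LS} with $D=O=M$, $\cC=\{g\}$ and $u_g=u_0$. We use the conformal normal coordinates of Lee--Parker \cite[Section 5]{LP}: $\nabla\Lambda_\xi(\xi)=0$, and the symmetrized covariant derivatives of $\Ric_{g_\xi}$ of order at most $3n$ vanish at $\xi$. Then $\det g_\xi=1+O(|x|^{2n})$ and $\Scal_{g_\xi}=O(|x|^2)$. The mean of $\Scal_{g_\xi}$ over $\{|x|=s\}$ is $-\frac{|W_g(\xi)|^2}{12n}s^2+O(s^4)$.

Let $Z$ be the closure of the interior of $\{W_g=0\}$. For $\xi$ in that interior, $g_\xi=e^{2\varphi}\delta$ in a suitable chart, with $\varphi=O(|x|^2)$. The uniqueness in \cite[Theorem 5.2]{LP} forces $\varphi=O(|x|^{3n})$. By continuity of the jets, $\Scal_{g_\xi}=O(|x|^n)$ uniformly for $\xi\in Z$.

\begin{lemma}\label{exp}
Let $n\ge10$ and $A_n'=\frac{c_n}{24n}\int|y|^2U^2$. Uniformly in $\xi\in M$,
\[
F(\mu,\xi)=A_nu_0(\xi)\mu^{\frac{n-2}2}-A_n'|W_g(\xi)|^2\mu^4-R(\mu,\xi)+O(\mu^6|\ln\mu|),
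\]
where $C^{-1}\mu^{n/2}\le R\le C\mu^{n/2}$. Uniformly in $\xi\in Z$,
\[
F(\mu,\xi)=A_nu_0(\xi)\mu^{\frac{n-2}2}+O(\mu^{n/2}).
\]
\end{lemma}

\begin{proof}
Since $u_0$ is a solution,
\[
I(u_0-B)=I(u_0)+I(B)+\int B^pu_0-R,\qquad R:=\frac1{2^*}\int\mathcal N(u_0,B),
\]
where $\mathcal N(s,t)=|s-t|^{2^*}-s^{2^*}-t^{2^*}+2^*(s^pt+st^p)$. For $0\le t\le s$, convexity gives $\mathcal N\ge2^*st^p-t^{2^*}\ge p\,st^p$. Taylor's formula gives $\mathcal N\le Cst^p$, because $p\le2$. As $\mathcal N$ is symmetric, $R$ is comparable to
\[
\int_{|x|<\sqrt\mu}B+\int_{|x|>\sqrt\mu}B^p,
\]
and hence to $\mu^{n/2}$.

We compute the other terms in the metric $g_\xi$, in which the bubble is radial:
\begin{align*}
\int B^pu_0\,dv_g&=A_nu_0(\xi)\mu^{\frac{n-2}2}+O(\mu^{\frac{n+2}2}|\ln\mu|),\\
I(B)&=\frac Sn+\frac{c_n}2\int\Scal_{g_\xi}(B/\Lambda_\xi)^2dv_{g_\xi}+O(\mu^{n-2}).
\end{align*}
The curvature term is $-A_n'|W_g(\xi)|^2\mu^4+O(\mu^6)$ in general, and $O(\mu^{n-2})$ on $Z$. Finally,
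\[
|\mathcal E|\le C\max(1,B)^{p-1}\min(1,B)+C|\Scal_{g_\xi}|B+C\mu^{\frac{n-2}2}.
\]
In $L^{2n/(n+2)}$, the first and third terms are $O(\mu^{(n+2)/4})$. The second is $O(\mu^3)$ in general, and $O(\mu^{(n-2)/2})$ on $Z$. We conclude since $I(u_{\mu,\xi})-I(u_0-B)=O(\|\mathcal E\|_{2n/(n+2)}^2)$.
\end{proof}

Extend $F$ continuously by $0$ at $\mu=0$. Let $\Omega_k$ be distinct components of $\Omega$. Their volumes tend to $0$, and so $\sup_{\Omega_k}d(\cdot,\partial\Omega_k)\to0$.

Suppose that $n=10$. Then $A_{10}=8\cdot80^4|\S^9|$ and $\int|y|^2U^2=80^6|\S^9|/84$, so $A_{10}'/A_{10}=\frac5{567}$. With $\Phi=u_0-\frac5{567}|W_g|^2$, and after decreasing $\mu_0$,
\[
A_{10}\Phi(\xi)\mu^4-C\mu^5\le F(\mu,\xi)\le A_{10}\Phi(\xi)\mu^4-C^{-1}\mu^5.
\]
The maximum of $F$ on $[0,\mu_0]\times\overline{\Omega_k}$ is therefore positive. At a maximum point, $\xi_k\in\Omega_k$ and $0<\mu_k\le C\max_{\overline{\Omega_k}}\Phi$, which tends to $0$.

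Suppose that $n\ge11$, so that $\Omega=M\setminus Z$. After decreasing $\mu_0$, we have $F>0$ on $(0,\mu_0]\times Z$. Each $\Omega_k$ contains a point where $W_g\ne0$, and there $F<0$ for small $\mu$. So the minimum of $F$ on $[0,\mu_0]\times\overline{\Omega_k}$ is negative. It is attained at a point with $\mu_k>0$ and $\xi_k\in\Omega_k$. Any limit point of $(\mu_k,\xi_k)$ has $\xi\in Z$ and $F\le0$, whence $\mu_k\to0$.

In both cases $(\mu_k,\xi_k)$ is an interior critical point for large $k$. Thus $u_{\mu_k,\xi_k}$ solves \eqref{Y}, and its energy is $S+E(u_0)+nF(\mu_k,\xi_k)$. \qed

\subsection{Construction of the metrics}

Since $E_\pm\ge S+E_1$, a $1$-regular metric belongs to $\mathcal B$ as soon as Theorem \ref{Th3} applies with $u_0=u_g$. Fix a nonzero algebraic Weyl tensor $W^*$ and set $\Pi_{ij}(x)=-\frac13W^*_{ikjl}x^kx^l$. The metric $\delta+t\Pi$ has Weyl tensor $tW^*$ at the origin. Recall that $E_1(g)<S$ whenever $W_g\not\equiv0$ \cite{Au}.

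\emph{The case $n\ge11$.} Let $g$ be conformally flat in a ball. In one part of this ball, make a small perturbation so that $W\not\equiv0$, and then apply Lemma \ref{generic}. In another part, choose a sequence of disjoint closed balls converging to a point outside all of them. In each, add to the flat conformal metric a cut-off multiple of $\Pi$, centered in that ball. If the coefficients tend to $0$ fast enough, the resulting metric is smooth, $C^\infty$-close to $g$ and $1$-regular. Its set $\Omega$ has infinitely many components. This proves (iii).

For general $g$, take normal coordinates at a point $x_0$. The metrics $g+\chi(x/r)(\delta-g)$ are flat near $x_0$, and tend to $g$ roughly and in $W^{2,q}$ as $r\to0$. So (iii) implies (i). If $W_g(x_0)=0$, the whole curvature tensor of $g_{x_0}$ vanishes at $x_0$. The same operation applied to $g_{x_0}$ then converges in $C^2$. This proves the ``if'' part of (ii). The converse is proved in Section \ref{S8}.

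\emph{The case $n=10$.} By Lemma \ref{generic} we may assume that $g$ is $1$-regular. Write $\Phi_g=u_g-\frac5{567}|W_g|^2$. In normal coordinates at $x_0$, consider $g+\chi(x/r)(\delta+t\Pi-g)$ for $0\le t\le t_0$. As $r\to0$, these metrics tend to $g$ in $W^{2,q}$ and roughly with distortion $1$, uniformly in $t$. By Lemma \ref{rough}(iv) they are $1$-regular, and $\Phi(x_0)$ is continuous in $t$. It is positive at $t=0$, and negative at $t=t_0$ if $t_0$ was chosen large. We may therefore assume that $\Phi_g(x_0)=0$, and in particular that $W_g(x_0)\ne0$.

\begin{lemma}\label{ten}
Let $g$ be $1$-regular with $\Phi_g=O(|x|^N)$ at $x_0$, where $N\ge1$. For every small $r$ there is a $1$-regular metric $g_r$ such that $\|g_r-g\|_{C^{N+1}}=O(r^{1/2})$ and
\[
\Phi_{g_r}=O(|x|^{N+1}),\qquad\Phi_{g_r}>0\text{ on }\{|x|=r/2\},\qquad\Phi_{g_r}<0\text{ on }\{|x|=2r\}.
\]
\end{lemma}

\begin{proof}
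Let $A$ be a constant symmetric matrix. The principal part at $x_0$ of the linearization of $-\frac5{567}|W|^2$ in the direction $\varphi A$ is $P\varphi=c\,W^{ikjl}(x_0)A_{ij}\partial_k\partial_l\varphi$, with $c\ne0$. Since $W_g(x_0)\ne0$, we can choose $A$ so that $P\ne0$. Then $P$ maps polynomials onto polynomials.

Let $\tau$ range over the unit ball of the space of polynomials of degree at most $N$. Choose polynomials $\varphi_\tau$, affine in $\tau$, with $P\varphi_\tau=\tau+|y|^{2N}(1-|y|^2)$. Set
\[
g_{r,\tau}=g+r^{N+3/2}\chi\Big(\frac x{3r}\Big)\varphi_\tau\Big(\frac xr\Big)A.
\]
The function $z=u_{g_{r,\tau}}-u_g$ solves
\[
\big(L_{g_{r,\tau}}-V(u_{g_{r,\tau}},u_g)\big)z=(L_g-L_{g_{r,\tau}})u_g.
\]
The right side is $O(r^{N-1/2})$ and supported in $B_{6r}$. By Lemma \ref{rough}(ii), $\|z\|_\infty=O(r^{N+1/2})$. Since $u_g>0$, Schauder estimates at scale $r$ give $r^{1/2-N}z(r\,\cdot)\to0$ in $C^\infty_{\rm loc}$. Consequently
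\[
r^{1/2-N}\Phi_{g_{r,\tau}}(ry)\to\tau(y)+|y|^{2N}(1-|y|^2)\quad\text{in }C^\infty(\overline{B_2}),
\]
uniformly in $\tau$. The Taylor polynomial of degree $N$ at $0$ of the left side is continuous in $\tau$, and converges uniformly to $\tau$. By Brouwer's theorem it vanishes at some $\tau_r\to0$. Take $g_r=g_{r,\tau_r}$.
\end{proof}

We apply the lemma for $N=1,2,\dots$, in a fixed chart, with radii $r_N$. Regularity and the strict signs on the spheres are open conditions in $C^2$. If $r_N\to0$ fast enough, the metrics therefore converge in $C^\infty$ to a $1$-regular metric, $C^2$-close to $g$, for which all these signs persist. The set $\{\Phi>0\}$ then has infinitely many components. This proves (i) for $n=10$. \qed

\section{Proof of Theorem \ref{Th2} -- Part 1: solutions from degenerate zeros}\label{S5}

We treat two situations together.

\smallskip
\noindent(N) A metric is \emph{admissible} if it is $2$-regular. We set $\Psi_g=u_g$ and $e(g)=S+E_2(g)$.

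\smallskip
\noindent(T) We take $M=\S^n$ and use the odd variant of Proposition \ref{LS}. A metric is \emph{admissible} if it is even, of positive type, and $E_1(g)>S/2$. Let $G$ be the Green's function of $L_g$, and $\tilde G_x=G(x,\cdot)-G(\iota x,\cdot)$. In a chart in which $g=\delta$, write
\[
\tilde G_x(z)=\Gamma(x-z)+H_g(x,z),\qquad m_g(x)=H_g(x,x).
\]
The function $H_g$ is symmetric, and harmonic in each variable. We set $\Psi_g=m_g$ and $e(g)=2S$.

\smallskip
Admissibility is open in $C^2$ (among even metrics in case (T)). We say that $g$ has an \emph{$\eps$-spike} if it has a sign-changing solution with $\|u\|_\infty>1/\eps$ and $|E(u)-e(g)|<\eps$. Our goal is an admissible metric with $\eps$-spikes for all $\eps>0$. Together with Theorem \ref{Th2}(i), this gives part (ii) in case (N). It gives part (iii) in case (T), where $E_2\ge2E_1>S$.

\begin{lemma}\label{mult}
In Proposition \ref{LS}, let the metrics of $\cC$ be admissible and Euclidean on $O$, and take $g_\xi=g$. There is a continuous map $\cM=(\cM_0,\cM')$ from $\cU\times(0,\mu_0]\times\overline D$ to $\R\times\R^n$, which vanishes only where $\lambda=0$, such that
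\[
\cM(g,\mu,\xi)\to\big(\Psi_g(\xi),\nabla\Psi_g(\xi)\big)\quad\text{as }\mu\to0,\text{ uniformly on }\cC\times\overline D.
\]
\end{lemma}

\begin{proof}
Write $u=u_{\mu,\xi}$ and $a=\mu^{(n-2)/2}$. Put $X_0v=v+\frac2{n-2}(x-\xi)\cdot\nabla v$, $X_jv=\partial_jv$, and
\[
\cP_j(v)=\int_{B_\rho(\xi)}(\Delta v-f(v))X_jv\,dx.
\]
We have $\cP_j(u)=\sum_i\lambda_i\int_{B_\rho(\xi)}\Theta_iX_ju$. After multiplying the columns $j\ge1$ by $\mu$, the matrix in this formula tends to an invertible one. So $\cP(u)$ is continuous in the parameters, and for small $\mu_0$ it vanishes only if $\lambda=0$. By the Pohozaev identities, $\cP_j(v)$ is also an integral over $\partial B_\rho(\xi)$ of a quadratic form in $(v,\nabla v)$ plus a multiple of $|v|^{2^*}$.

Consider first case (N), along a sequence with $\mu\to0$ on which $(g,\xi)$ converges in $\cC\times\overline D$. Let $z=u_g-u$ and $R=(L_g-f'(u_g))z$. For every $\eps>0$,
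\[
|R|\le\eps|z|+C_\eps|z|^p+\sum|\lambda_i\Theta_i|,\qquad\|\lambda_i\Theta_i\|_1=o(a).
\]
The Green's function $\mathcal G$ of $L_g-f'(u_g)$ is $O(d^{2-n})$. Hence $\|z\|_1+\|z\|_{L^{n/(n-2),\infty}}\le C\|R\|_1$. Let $\Sigma=M\setminus B_{\ell\mu}(\xi)$, with $\ell\ge2$. Interpolation gives
\[
\int_\Sigma|z|^p\le C\|z\|_{L^{n/(n-2),\infty}}\|z\|_{L^{2^*}(\Sigma)}^{p-1},
\]
and so
\[
\int_\Sigma|R|\le\big(C\eps+C_\eps\|z\|_{L^{2^*}(\Sigma)}^{p-1}\big)\|R\|_1.
\]
Since $z-B\to0$ in $H^1$, the bracket is as small as we please if we take $\eps$ small, then $\ell$ large, then $\mu$ small. For the same reason, $\mu^{(n+2)/2}R(\xi+\mu\,\cdot)\to U^p$ in $L^1(B_\ell)$. Therefore $\|R\|_1=O(a)$, and $R/a$ converges as a measure to $A_n$ times the Dirac mass at $\lim\xi$.

Away from that point, $u$ converges strongly in $L^{2^*}$. It is thus locally bounded there, by a localized form of the argument for Lemma \ref{rough}(iii). In that region $L_gz=V(u_g,u)z$, and we obtain
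\begin{equation}\label{far}
z=aA_n\big(\mathcal G(\xi,\cdot)+o(1)\big)\quad\text{in }C^1\text{ near }\partial B_\rho(\xi).
\end{equation}
Now $\cP_j(u_g)=0$, and $D\cP_j(u_g)\psi=\int_{B_\rho(\xi)}(\Delta\psi-f'(u_g)\psi)X_ju_g$ for $\psi\in C^2$. By mollifying the Dirac mass, we see that the boundary expression for $D\cP_j(u_g)\mathcal G(\xi,\cdot)$ equals $X_ju_g(\xi)$. So $\cM=-\cP(u)/(aA_n)$ has the required limit.

In case (T), the same argument with two concentration points gives \eqref{far} with $\tilde G_\xi$ in place of $\mathcal G(\xi,\cdot)$. Thus $(aA_n)^{-2}\cP_j(u)$ tends to the quadratic part of the boundary integral, evaluated at $\Gamma(\cdot-\xi)+H_g(\xi,\cdot)$. The term quadratic in $H_g$ vanishes by harmonicity. The term quadratic in $\Gamma$ vanishes because it is independent of $\rho$ and homogeneous in $\rho$ of nonzero degree. As above, the cross term is the value at $\xi$ of $X_jH_g(\xi,\cdot)$. This is $m_g(\xi)$ for $j=0$ and $\frac12\partial_jm_g(\xi)$ for $j\ge1$. We take $\cM=(aA_n)^{-2}(\cP_0,2\cP_1,\dots,2\cP_n)(u)$.
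\end{proof}

A \emph{crossing family} is a compact connected set $\cC$ of admissible metrics, all Euclidean on a coordinate domain $O$, together with an open set $D\Subset O$, such that:
\begin{itemize}
\item for $g\in\cC$, $\nabla\Psi_g\ne0$ on $\partial D$ and $\deg(\nabla\Psi_g,D,0)\ne0$;
\item there are $g^\pm\in\cC$ such that $\pm\Psi_{g^\pm}>0$ at all critical points of $\Psi_{g^\pm}$ in $D$.
\end{itemize}
In case (N), the sign of $u_g$ is chosen continuously on $\cC$.

\begin{lemma}\label{deg}
Let $\cC$ be a crossing family. Either some $g\in\cC$ has $\eps$-spikes for all $\eps$, or for each $\eps$ there is $g\in\cC$ such that all metrics of $\cU$ sufficiently $C^2$-close to $g$ have an $\eps$-spike.
\end{lemma}

\begin{proof}
Decrease $\mu_0$ so that $\cM'\ne0$ on $\cC\times(0,\mu_0]\times\partial D$. Whenever $\cM(g,\mu,\cdot)\ne0$ on $\overline D$ and $\cM'(g,\mu,\cdot)\ne0$ on $\partial D$, the integer
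\[
d(g,\mu)=\deg\big(\cM'(g,\mu,\cdot),\ D\cap\{\cM_0(g,\mu,\cdot)>0\},\ 0\big)
\]
is defined. It is locally constant in $(g,\mu)$.

Assume that the first alternative fails. Then, for each $g\in\cC$, $d(g,\mu)$ is defined for all small $\mu$, with a constant value $d(g)$. By Lemma \ref{mult}, $d(g^+)\ne0$ and $d(g^-)=0$. As $\cC$ is connected, $d$ fails to be locally constant at some $g_*\in\cC$.

Choose $\mu_1$ so small that $d(g_*,\mu_1)=d(g_*)$ and that each zero of $\cM$ with $\mu\le\mu_1$ yields an $\eps$-spike. Choose $g\in\cC$ near $g_*$ with $d(g,\mu_1)=d(g_*)\ne d(g)$. Then choose $\mu_2<\mu_1$ with $d(g,\mu_2)=d(g)$. For $g'\in\cU$ near $g$, we still have $d(g',\mu_1)\ne d(g',\mu_2)$, and $\cM'\ne0$ on $[\mu_2,\mu_1]\times\partial D$. Hence $\cM(g',\cdot,\cdot)$ vanishes somewhere in $[\mu_2,\mu_1]\times D$.
\end{proof}

In the next two sections we define classes $\cA_N$ of admissible metrics with a base point, at which $\Psi_g$ is degenerate to order $N$. We show that they have the following property.

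\smallskip
\noindent(H) \emph{If $(g,x_0)\in\cA_N$, there are crossing families $\cC$ arbitrarily close to $g$ in $C^{N-3}$, whose members differ from $g$ only in an arbitrarily small neighborhood of $x_0$. Each member belongs to $\cA_{N+1}$, with a base point in that neighborhood and outside $\overline O$.}

\smallskip
In case (T), the antipodal copies of these sets are understood to be included.

\begin{proposition}\label{iter}
If $\cA_{N_0}\ne\emptyset$ and \textup{(H)} holds for all $N\ge N_0$, then some admissible metric has $\eps$-spikes for all $\eps>0$.
\end{proposition}

\begin{proof}
By (H) we may assume that $N_0\ge5$. We may also assume that the first alternative of Lemma \ref{deg} never occurs. Given $g_N\in\cA_N$, property (H) and Lemma \ref{deg} provide $g_{N+1}\in\cA_{N+1}$, a set $O_N$ and $\eta_N>0$ with the following property. Every metric (even, in case (T)) that equals $g_{N+1}$ on $O_N$ and is $\eta_N$-close to it in $C^2$ is admissible and has a $1/N$-spike. By (H), we can arrange inductively that the base point and the support of $g_{N+1}-g_N$ avoid $\overline{O_j}$ for all $j<N$, and that
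\[
\|g_{N+1}-g_N\|_{C^{N-3}}\le2^{-N}\min\big(1,\min_{j<N}\eta_j\big).
\]
The metrics $g_N$ then converge in $C^\infty$, and the limit has the required property.
\end{proof}

\section{Proof of Theorem \ref{Th2} -- Part 2: a bubble on the nodal set}\label{S6}

\subsection{Plugs}

A \emph{plug} is a metric $\gamma$ on $\R^n$ that equals $\delta$ outside a compact set and satisfies $\int\varphi L_\gamma\varphi\ge c\|\varphi\|_{2^*}^2$ on $C_c^\infty(\R^n)$ for some $c>0$. The operator $L_\gamma$ is then coercive on $D^{1,2}(\R^n)$; let $G_\gamma$ be its Green's function.

For a harmonic polynomial $P$, let $P_\gamma$ be the solution of $L_\gamma P_\gamma=0$ such that $P_\gamma-P\to0$ at infinity. The maximum principle gives $1_\gamma>0$. Let $K(\gamma)$ be the least $K$ such that $\delta/K\le1_\gamma^{p-1}\gamma\le K\delta$. For compactly supported trace-free $h$, formula \eqref{var} gives
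\[
\dot P_h(x):=\frac d{dt}\Big|_{t=0}P_{\gamma e^{th}}(x)=\int\langle h,T_\gamma(G_\gamma(x,\cdot),P_\gamma)\rangle\,dv_\gamma
\]
for $x$ outside the support of $h$. We write $\cH_N$ for the space of harmonic polynomials of degree at most $N$, and $j_q^N$ for the Taylor polynomial of degree $N$ at $q$ in a flat chart.

\begin{lemma}\label{Tnz}
Let $v$ and $\psi$ be nonzero homogeneous harmonic functions on $\R^n\setminus\{0\}$, of degrees $d\ge1$ and $d'<0$. Then $T_\delta(v,\psi)\not\equiv0$.
\end{lemma}

\begin{proof}
The equation $T_\delta(v,\psi)=0$ reads
\[
n(\partial_iv\,\partial_j\psi+\partial_jv\,\partial_i\psi)-2(\nabla v\cdot\nabla\psi)\delta_{ij}=(n-2)(\psi\,\partial_{ij}v+v\,\partial_{ij}\psi).
\]
The function $v$ changes sign, so by Hopf's lemma its zero set contains a hypersurface on which $\nabla v\ne0$. Contracting with $x^j$ on this hypersurface gives
\[
\big(nd'-(n-2)(d-1)\big)\psi\nabla v=2(\nabla v\cdot\nabla\psi)\,x.
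\]
There $x\perp\nabla v$, and the numerical factor on the left is negative. So $\psi$ and its normal derivative vanish on the hypersurface, which forces $\psi\equiv0$.
\end{proof}

\begin{lemma}\label{control}
Let $P\ne0$, and let $q_1,\dots,q_l$ be distinct zeros of $P_\gamma$ near which $\gamma$ is flat. Let $h$ range over trace-free tensors compactly supported in $\R^n\setminus\{q_1,\dots,q_l\}$. Then $h\mapsto(j^N_{q_i}\dot P_h)_i$ is onto $(\cH_N)^l$.
\end{lemma}

\begin{proof}
Otherwise there are $P_i\in\cH_N$, not all zero, with $\sum_iP_i(\partial)\dot P_h(q_i)=0$ for all $h$. The function $\psi=\sum_iP_i(\partial_x)G_\gamma(q_i,\cdot)$ then satisfies $T_\gamma(\psi,P_\gamma)=0$ away from the $q_i$. Choose $i$ with $P_i\ne0$. At $q_i$, the leading homogeneous term of $\psi$ is nonzero and has negative degree. That of $P_\gamma$ is nonzero by unique continuation, and has positive degree. These two terms contradict Lemma \ref{Tnz}.
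\end{proof}

\begin{lemma}\label{plug}
For every large integer $k$ there are a plug $\gamma$ and a point $q$, near which $\gamma$ is flat, such that $(y_1)_\gamma$ and its gradient vanish at $q$. Moreover, there are two functions in $C_c^\infty(\R^n)$, with disjoint supports, whose quotients for $\gamma$ are $O(k^{-2/n})$.
\end{lemma}

\begin{proof}
Write the points of $\S^n$ as $x=(e^{i\theta}\cos s,\,\omega\sin s)$, with $\omega\in\S^{n-2}$ and $0\le s\le\pi/2$. Let $p_j=(e^{2\pi ij/k},0)$, and set
\[
G=\sum_{j=0}^{k-1}|x-p_j|^{2-n},\qquad v=\omega_1\sin s\sum_{j=0}^{k-1}|x-p_j|^{-n}.
\]
These functions are annihilated by the round conformal Laplacian away from the $p_j$. Consider the arc $\{\theta=\pi/k,\ \omega=e_1,\ 0\le s\le\pi/4\}$. On it, $v/G$ vanishes at $s=0$ and is bounded independently of $k$ at $s=\pi/4$. At $s=1/k$ we have $v\ge ck^{n-1}$ and $G\le Ck^{n-2}\ln k$. For large $k$, the maximum of $v/G$ on the arc thus exceeds its values at both ends.

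The functions $G$ and $v$ descend to the quotient by $\theta\mapsto\theta+2\pi/k$. With $\vartheta=k\theta$, its metric is $ds^2+k^{-2}\cos^2\!s\,d\vartheta^2+\sin^2\!s\,d\omega^2$. Let $\ell=\pi/2-\eps/4$. Let $a$ and $b$ be concave monotone functions on $[0,\ell]$ obtained by smoothing the corners of
\[
\min(k^{-1}\cos s,\ \ell-s)\qquad\text{and}\qquad\min\big(\sin s,\ \cos(\eps/2)\big).
\]
Then $\gamma_\eps=ds^2+a^2d\vartheta^2+b^2d\omega^2$ is a smooth metric on the standard sphere. It has nonnegative sectional curvature, and equals the quotient metric on $\{s<\pi/2-\eps\}$. In particular it is of positive type.

Let $G_\eps$ and $v_\eps$ be the solutions of $L_{\gamma_\eps}w=0$ away from $p_0$ that differ from $G$ and $v$ by smooth functions near $p_0$. We claim that they converge to $G$ and $v$ on the arc. Let $\zeta(s)$ be a cutoff equal to $1$ near $0$ and supported in $[0,\pi/4)$. Then $L_{\gamma_\eps}(G_\eps-\zeta G)$ is a fixed smooth function supported in $\{s<\pi/4\}$. Since the scalar curvature is nonnegative, and equal to $n(n-1)$ on $\{s<\pi/2-\eps\}$, the functions $G_\eps-\zeta G$ are bounded in $H^1$ of that region. Any limit lifts to an $H^1$ solution on $\S^n\setminus\S^{n-2}$ of the equation satisfied by $(1-\zeta)G$. As $\S^{n-2}$ has zero capacity, the two are equal. The same argument applies to $v$.

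For small $\eps$, the restriction of $v_\eps/G_\eps$ to the arc therefore has an interior maximum point $q$. Let $\kappa$ be the maximum value. The function $v_\eps/G_\eps$ is invariant under $\vartheta\mapsto-\vartheta$ and under the stabilizer $O(n-2)$ of $e_1$. Near $q$, the common fixed set of these symmetries is the arc. Hence $v_\eps-\kappa G_\eps$ and its full gradient vanish at $q$.

Finally, multiply $\gamma_\eps$ by a conformal factor which makes it flat near $q$ and which equals $|x-p_0|^{-4}$ near $p_0$. By the disc theorem, the punctured sphere becomes a plug, with the stereographic coordinates near infinity. The function $v_\eps-\kappa G_\eps$ becomes a solution of the form $y_1-\kappa+o(1)$, and a translation removes $\kappa$. For the last claim, use two fixed functions of $s$ with disjoint supports in $(0,\pi/4)$.
\end{proof}

We now insert a plug $\gamma$, Euclidean outside $B_{R_0}$, into $(M,g)$ at scale $r$. In normal coordinates at a point $x_0$, set
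\[
g[\gamma,r]=\gamma(x/r)+\Big(1-\chi\Big(\frac x{R_0r}\Big)\Big)(g-\delta).
\]
This metric equals $g$ outside $B_{2R_0r}$.

\begin{lemma}\label{insert}
Let $g$ be of positive type. Let $r\to0$, let $\gamma_r\to\gamma$ smoothly, all these plugs being Euclidean outside $B_{R_0}$, and set $g_r=g[\gamma_r,r]$. Then $g_r$ is of positive type for small $r$.

Assume further that $g$ is $2$-regular with $E_2(g)<K(\gamma)^{-n^2/2}S$, and that $u_g=P+O(|x|^{d+1})$, where $P$ is a homogeneous harmonic polynomial of degree $d\in\{1,2\}$. Then $g_r$ is $2$-regular for small $r$, $E_2(g_r)\to E_2(g)$, and
\begin{equation}\label{ins1}
r^{-d}u_{g_r}(r\,\cdot)\to P_\gamma\quad\text{in }C^2_{\rm loc}(\R^n).
\end{equation}
If in addition $g$ is flat near $x_0$ and $\gamma_r=\exp(\eps_rh_r)$, with $\eps_r\to0$ and trace-free $h_r\to h$, then
\begin{equation}\label{ins2}
\eps_r^{-1}r^{-d}(u_{g_r}-u_g)(r\,\cdot)\to\dot P_h\quad\text{in }C^2_{\rm loc}(\R^n).
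\end{equation}
\end{lemma}

Since the sequences are arbitrary, these limits are uniform over compact families of plugs.

\begin{proof}
Fix a small $\rho>0$. Suppose that $\zeta$ satisfies $|\nabla^i\zeta|\le C(1+|y|)^{2-n-i}$ for $i\le2$ and that $L_{\gamma_r}\zeta$ is supported in a fixed ball. Put $\zeta^r=\chi(x/\rho)\zeta(x/r)$. Since $g=\delta+O(|x|^2)$, we have for small $r$
\begin{equation}\label{transplant}
L_{g_r}\zeta^r=r^{-2}(L_{\gamma_r}\zeta)(x/r)+O\big((1+|x|/r)^{2-n}\big).
\end{equation}
Apply this to $\zeta=1_{\gamma_r}-1$, and let $\varphi_r=1+\zeta^r$. We find that $L_{g_r}\varphi_r$ is bounded and tends to $c_n\Scal_g$ away from $x_0$. Thus $\varphi_r^{p-1}g_r\to g$ roughly, with distortion $K(\gamma)$. The claims on positivity, regularity and energy follow from Lemma \ref{rough} and conformal invariance. Moreover, $V_r=V(u_{g_r},u_g)$ tends to $f'(u_g)$ boundedly and in measure. As $\varphi_r^{\pm1}$ is bounded, the estimate of Lemma \ref{rough}(ii) holds for $L_{g_r}-V_r$.

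Set $\eps_r=1$ in the case of \eqref{ins1}. The function $z_r=\eps_r^{-1}r^{-d}(u_{g_r}-u_g)$ solves
\[
(L_{g_r}-V_r)z_r=\eps_r^{-1}r^{-d}(L_g-L_{g_r})u_g=:r^{-2}F_r(x/r).
\]
The functions $F_r$ are supported in a fixed ball. Since $u_g\in C^3$, they converge in $C^1$, to $-L_\gamma P$ in the first case and to $-\frac d{dt}|_{t=0}L_{e^{th}}P$ in the second. Let $\zeta_r=L_{\gamma_r}^{-1}F_r$, which converges to $P_\gamma-P$ or to $\dot P_h$ respectively. By \eqref{transplant}, $(L_{g_r}-V_r)(z_r-\zeta_r^r)\to0$ in $L^n$. Hence $z_r-\zeta_r^r\to0$ uniformly, and Schauder estimates at scale $r$ finish the proof.
\end{proof}

\subsection{Prescribing a singular zero}

\begin{proposition}\label{Q}
For every nonzero harmonic quadratic form $Q$, there is a $2$-regular metric on $M$ with $E_2(g)<S/2$, and a chart in which $g=\delta$ and $u_g=Q+O(|x|^3)$.
\end{proposition}

\begin{proof}
Let $\mathcal Q$ be the set of forms for which the statement holds. In this proof, $j^2_q$ is followed by the removal of the trace of the Hessian, so that it takes values in $\cH_2$. This trace vanishes anyway at a zero of a solution, by \eqref{Y}.

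Inserting the plugs of Lemma \ref{plug}, with $k$ large, gives metrics of positive type with $E_2$ arbitrarily small. By Lemma \ref{generic} we may take them $2$-regular. Now fix one plug $(\gamma,q)$ from Lemma \ref{plug}, with $|q|<R_0$. Then choose a $2$-regular $g$ with $E_2(g)<\frac12K(\gamma)^{-n^2/2}S$. By Hopf's lemma, $u_g$ has a zero $x_0$ at which its gradient does not vanish. We may assume that $u_g=P+O(|x|^2)$ with $P=cx_1$ and $c\neq0$.

Lemma \ref{control} gives tensors $h_t$, linear in $t\in\cH_2$, such that $t\mapsto j_q^2P_{\gamma e^{h_t}}$ is a local diffeomorphism at $0$. Its value at $0$ has no constant or linear term, so it covers some nonzero quadratic form. By \eqref{ins1} and degree theory, for small $r$ there is a $t$ such that the $2$-jet at $rq$ of the solution for $g[\gamma e^{h_t},r]$ is a nonzero quadratic form. Thus $\mathcal Q\ne\emptyset$.

Next, let $Q_0\ne0$. Apply Lemma \ref{control} with $\gamma=\delta$, $P=Q_0$ and $q_1=0$. We get tensors $h_t$ such that $t\mapsto j_0^2(Q_0)_{e^{h_t}}-Q_0$ has nonzero degree on a small ball, on which $K(e^{h_t})^{n^2/2}<2$. The same is true of $t\mapsto j_0^2Q_{e^{h_t}}-Q'$ when $Q$ and $Q'$ are close to $Q_0$. For such forms, \eqref{ins1} shows that $Q\in\mathcal Q$ implies $Q'\in\mathcal Q$. So $\mathcal Q$ is open and closed in the connected set of nonzero harmonic quadratic forms.
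\end{proof}

\subsection{The induction in case (N)}

Solve $\Delta\bar u=f(\bar u)$ in the unit disc of $\R^2$ by the implicit function theorem, with a small multiple of $x_1x_2$ as boundary value. The solution is odd in $x_1$ and in $x_2$, and $\bar u=Q+O(|x|^3)$ with $Q=cx_1x_2$, $c\neq0$. We regard $\bar u$ as a function of $x=(x',x'')\in\R^2\times\R^{n-2}$. Let $\cA_N$ consist of the $2$-regular metrics with a chart, centered at the base point, in which
\[
g=\delta\qquad\text{and}\qquad u_g-\bar u=O(|x|^N).
\]
By Proposition \ref{Q}, $\cA_3\ne\emptyset$. Solutions need not be smooth on their nodal set, so we need a substitute for the Taylor polynomial. It is based on a classical device, see \cite{Be}.

\begin{lemma}\label{J}
Let $\mathbb B$ be a closed ball centered at $0$. There is a continuous map $J(w,V)\in\cH_N$, defined for $w,V\in C^0(\mathbb B)$ with $V$ small and $\Delta w=Vw$, such that $J(w,0)=j_0^Nw$, and such that $J(w,V)=0$ implies $w=O(|y|^{N+1})$.
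\end{lemma}

\begin{proof}
Let $X$ be the Banach space of continuous functions on $\mathbb B$ that are $O(|y|^{N+1})$. For $F\in X$, let $\mathcal TF(y)=\int_{\mathbb B}j_0^N[\Gamma(\cdot-z)](y)F(z)\,dz$, which belongs to $\cH_N$. Splitting the integral at $|z|=2|y|$ shows that $\mathcal KF=\Gamma*F-\mathcal TF$ defines a bounded operator on $X$. The function $w^0=w-\Gamma*(Vw)$ is harmonic. Set
\[
\tilde w=(1-\mathcal KV)^{-1}(w^0-j_0^Nw^0)\in X,\qquad J=j_0^Nw^0+\mathcal T(V\tilde w).
\]
Then $(w-\tilde w)-\Gamma*(V(w-\tilde w))=J$. Since $V$ is small, $J=0$ implies $w=\tilde w$.
\end{proof}

\begin{proof}[Proof of \textup{(H)} for $N\ge3$]
Let $g\in\cA_N$, and let $e$ be a unit vector in $\{0\}\times\R^{n-2}$. Let $t=(\sigma,\tau)$ range over the product of $[-1,1]$ and the closed unit ball of $\cH_N$. Both $0$ and $e$ are zeros of $Q$. Lemma \ref{control}, with $\gamma=\delta$, gives tensors $h_t$, affine in $t$ and supported in a fixed compact subset of $\R^n\setminus\{0,e\}$, such that $v_t=\dot Q_{h_t}$ satisfies
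\[
j_0^Nv_t=\tau,\qquad v_t(y)=\sigma+|y''-e|^2-(n-2)y_1^2+O(|y-e|^3).
\]
Put $\eps=r^{N-5/2}$ and $g_{r,t}=g[e^{\eps h_t},r]$. Then $\|g_{r,t}-g\|_{C^{N-3}}=O(r^{1/2})$. With $\bar u^r=r^{-2}\bar u(r\,\cdot)$, write
\[
r^{-2}u_{g_{r,t}}(r\,\cdot)=\bar u^r+\eps w_{r,t}.
\]
The definition of $\cA_N$ and elliptic estimates give $r^{-2}u_g(r\,\cdot)-\bar u^r=O(r^{N-2})=o(\eps)$ in $C^1_{\rm loc}$. By \eqref{ins2}, $w_{r,t}\to v_t$ in $C^1_{\rm loc}$, uniformly in $t$.

On a fixed small ball about $0$ we have $\Delta w_{r,t}=V_{r,t}w_{r,t}$, where $V_{r,t}=O(r^2)$. So $J(w_{r,t},V_{r,t})$ is continuous in $t$ and tends uniformly to $\tau$. By the Leray--Schauder continuation theorem (see \cite{Bro}), for small $r$ its zero set contains a compact connected set which meets both $\{\sigma=1\}$ and $\{\sigma=-1\}$. The corresponding metrics form a set $\cC\subset\cA_{N+1}$, with the same base point as $g$.

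It remains to check that $\cC$ is a crossing family. In the variable $y$, take $D=\{|y'|<\rho,\ |y''-e|<\rho\}$. Here $\rho$ is fixed and so small that a neighborhood $O$ of $\overline D$ stays away from $0$ and from the supports of the $h_t$, and that
\[
|v_t-\sigma|<\tfrac12\ \text{ on }\overline D,\qquad(y''-e)\cdot\nabla''v_t>0\ \text{ on }\overline D\cap\{|y''-e|=\rho\}.
\]
Recall that $\bar u^r\to Q$ in $C^2(\overline D)$ and that $\bar u^r$ does not depend on $y''$. On $\partial D$, the gradient of $\bar u^r+\eps w_{r,t}$ is therefore linearly homotopic to $(\nabla'Q,y''-e)$ through nonvanishing fields. Its degree is $-1$. At a critical point in $D$ we have $|y'|\le C|\nabla'\bar u^r|=O(\eps)$, so that $\bar u^r=O(\eps^2)$. The critical value is thus $\eps(v_t+o(1))$, which has the sign of $\sigma$ when $\sigma=\pm1$.
\end{proof}

Proposition \ref{iter} now provides the metric required for Theorem \ref{Th2}(ii).

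\section{Proof of Theorem \ref{Th2} -- Part 3: two bubbles of opposite signs}\label{S7}

We turn to case (T), and now write $x=(x_1,x')\in\R\times\R^{n-1}$. Let $\cA_N$ consist of the admissible metrics with a Euclidean chart, centered at the base point, in which:
\begin{itemize}
\item $\nabla m_g(0)=0$, and the Hessian of $m_g$ in $x'$ is positive definite at $0$;
\item $\nabla_z^2H_g(0,0)\ne0$;
\item $\nu_g(x_1):=\min_{x'}m_g(x_1,x')=O(|x_1|^N)$, the minimum being over small $x'$.
\end{itemize}

\begin{lemma}
The set $\cA_N$ is nonempty for every $N$.
\end{lemma}

\begin{proof}
Let $g_0$ be the round metric, in the coordinates $(s,\theta,\omega)$ of Lemma \ref{plug}. Fix $0\ne\eta\in C_c^\infty((1,2))$ and put $V=\kappa\rho^{n-4}\eta(s/\rho)^2$, where $\kappa>0$ is bounded and $\rho$ is small. Then $\|V\|_{n/2}=O(\rho^{n-2-2/n})$, which tends to $0$.

We first study $L_V=L_{g_0}-V$. Use the stereographic chart in which $g_0=(1+|x|^2/4)^{-2}\delta$ and the circle $\{s=0\}$ is the $x_1$-axis. All regular parts are computed after the conformal change to $\delta$. For $g_0$, the regular part is smooth, with value $-c_0<0$ at $(0,0)$. With $\tilde G$ denoting the odd Green's function of $g_0$, that of $L_V$ is
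\[
\tilde G_x(z)+\tfrac12\big\langle V^{1/2}\tilde G_x,\ (1-V^{1/2}L_{g_0}^{-1}V^{1/2})^{-1}V^{1/2}\tilde G_z\big\rangle_{L^2(\S^n)}.
\]
The operator $V^{1/2}L_{g_0}^{-1}V^{1/2}$ has norm $O(\|V\|_{n/2})$. By dominated convergence, the regular part $H_V$ satisfies, as $\rho\to0$,
\[
H_V(\rho y,\rho z)\to H^\kappa(y,z):=-c_0+\kappa\int_{\R^n}\eta(|w'|)^2\,\Gamma(y-w)\Gamma(z-w)\,dw
\]
uniformly for $|y|,|z|\le1/2$. By harmonicity the convergence is smooth near $(0,0)$. The number $H^\kappa(0,0)$ changes sign at some $\kappa_0>0$. Moreover, at the origin,
\begin{equation}\label{signs}
\sum_i\partial_{y_i}^2\big[H^\kappa(y,y)\big]=2\kappa\!\int\!\eta^2|\nabla\Gamma|^2>0,\qquad\partial_{z_1}^2H^\kappa=-\kappa\!\int\!\eta^2(\partial_1\Gamma)^2<0.
\end{equation}

Next we produce the potential from an oscillating metric. That oscillations lower the scalar curvature is a well-known effect, see for instance \cite{Lo}. Define $\alpha(s)$, a constant multiple of $\eta(s/\rho)$, by $\frac12c_n(n-1)(n-2)\alpha^2=V$. With $\beta=j^{-1}\alpha(s)\cos(js)$, let
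\[
g_j=ds^2+e^{2(n-2)\beta}\cos^2\!s\,d\theta^2+e^{-2\beta}\sin^2\!s\,d\omega^2.
\]
These metrics are $O(2)\times O(n-1)$-invariant, and in particular even. They have the round volume form, and
\[
\Scal_{g_j}=\Scal_{g_0}+2(n-2)(\tan s+\cot s)\beta'-(n-1)(n-2)\beta'^2+O(1/j).
\]
So $c_n\Scal_{g_j}\to c_n\Scal_{g_0}-V$ weakly-$*$ in $L^\infty$ as $j\to\infty$. By Rellich's theorem, $L_{g_j}\to L_V$ in the norm of operators from $H^1$ to $H^{-1}$. Since $g_j=g_0$ on $\{s<\rho\}$, the regular parts converge smoothly near $(0,0)$. Also $\liminf E_1(g_j)^{2/n}\ge S^{2/n}-\|V\|_{n/2}$.

Take $\rho$ small and then $j$ large. For all $\kappa\in[\kappa_0/2,2\kappa_0]$, the metric $g_j$ is then admissible and the signs in \eqref{signs} persist. For some $\kappa$ in this interval, $m(0)=0$. Make this metric Euclidean near $0$ by an even conformal factor. The symmetries act in the chart by M\"obius maps, under which $m$ is multiplied by positive functions. Hence $m$ vanishes on the $x_1$-axis, and is radial in $x'$. By \eqref{signs}, its Hessian in $x'$ is positive definite. So $\nu\equiv0$, and all three conditions hold.
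\end{proof}

\begin{proof}[Proof of \textup{(H)} for $N\ge n+3$]
Let $g\in\cA_N$. The function $H_g$ is symmetric and vanishes with its gradient at $(0,0)$. Let $H_2$ be its quadratic part, and let $P=H_2(0,\cdot)$, which is nonzero and harmonic. The form $m_2(y)=H_2(y,y)$ is nonnegative, and its kernel is spanned by a vector $e=(1,e')$. For $y\in\R e$, the function $H_2(y,\cdot)$ vanishes with its gradient at $y$. Therefore
\begin{equation}\label{line}
H_2(y,z)=P(z-y)\qquad(y\in\R e).
\end{equation}

Let $h$ be trace-free and compactly supported in $\R^n\setminus\R e$, and put $\eps=r^{N-5/2}$. Let $g_r$ be the even metric equal to $\exp(\eps h(x/r))$ in the chart and to $g$ away from the chart and its antipodal image. Suppose that $y$ and $z$ stay in a compact set disjoint from the support of $h$. Then $\|(L_{g_r}-L_g)\tilde G_{ry}\|_{2n/(n+2)}=O(\eps r^{1-n/2})$. The resolvent identity and \eqref{var} give
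\[
(H_{g_r}-H_g)(ry,rz)=\eps\int\big\langle h(x/r),T_\delta(\tilde G_{ry},\tilde G_{rz})\big\rangle\,dx+O(\eps^2r^{2-n}).
\]
By harmonicity, this expansion may be differentiated in $y$ and $z$. Since $\eps r^{-n}\to0$, the second derivatives of $H_{g_r}-H_g$ tend to $0$ there.

On the diagonal, the leading term cancels because $T_\delta(\Gamma,\Gamma)=0$. We obtain, with smooth convergence,
\begin{equation}\label{dm}
\frac{(m_{g_r}-m_g)(ry)}{\eps r^2}\to v_h(y):=2\int\big\langle h,T_\delta\big(\Gamma(\cdot-y),H_2(y,\cdot)\big)\big\rangle.
\end{equation}
By \eqref{line}, $v_h(se)=2\int\langle h(z),K(z-se)\rangle\,dz$, where $K=T_\delta(\Gamma,P)$. This tensor is homogeneous of degree $2-n$, and nonzero by Lemma \ref{Tnz}. No derivative $\partial_e^iK$ vanishes identically, because $K$ decays along lines. Looking at the most singular terms at $0$ and at $e$, we see that the tensors $\partial_e^iK$ and $\partial_e^iK(\cdot-e)$, $i\ge0$, are linearly independent. So finite jets of $s\mapsto v_h(se)$ at $0$ and $1$ can be prescribed arbitrarily.

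Let $t=(\sigma,\tau)$, where $|\sigma|\le1$ and $\tau$ lies in the closed unit ball of polynomials in $s$ of degree at most $N$. Choose $h_t$, affine in $t$, such that
\[
v_{h_t}(se)=\tau(s)+O(|s|^{N+1}),\qquad v_{h_t}(se)=\sigma+(s-1)^2+O(|s-1|^3).
\]
Let $g_{r,t}$ be the corresponding metrics. They are $O(r^{1/2})$-close to $g$ in $C^{N-3}$, and hence admissible. Fix a thin tube about the segment $[-1,2]e$ that avoids the supports. In it, $r^{-2}m_{g_{r,t}}(ry)$ converges smoothly to $m_2$. It thus has a unique critical point in each slice $\{y_1=s\}$. This point is a non-degenerate minimum, and tends to $se$ smoothly in $s$. Let $\nu_{r,t}(s)$ be the minimum value. We have $r^{-2}\nu_g(rs)=o(\eps)$ with all derivatives in $s$, so \eqref{dm} gives
\[
\eps^{-1}\nu_{r,t}(s)\to v_{h_t}(se)\quad\text{in }C^\infty([-1,2]),\text{ uniformly in }t.
\]

As in Section \ref{S6}, there is a compact connected set of parameters, meeting $\{\sigma=1\}$ and $\{\sigma=-1\}$, on which $j_0^N\nu_{r,t}=0$. The corresponding metrics belong to $\cA_{N+1}$, the new base point being the minimum point in the slice $s=0$. Let $D$ be the part of the tube where $|s-1|<\rho$, with $\rho$ small and fixed, and let $O$ be a small neighborhood of $\overline D$. There $\nu_{r,t}''>0$, and $\nu_{r,t}'$ changes sign. So $m_{g_{r,t}}$ has exactly one critical point in $\overline D$. It is an interior non-degenerate minimum, and its value has the sign of $\sigma$ when $\sigma=\pm1$. We have obtained a crossing family.
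\end{proof}

Proposition \ref{iter} now provides the metric required for Theorem \ref{Th2}(iii).

\section{The lower bounds and the end of the proofs}\label{S8}

We use the following result of Premoselli--V\'etois. Suppose that solutions of \eqref{Y} satisfy $u_k=u_0-B_k+o(1)$ in $H^1(M)$. Here $u_0$ is a positive solution, and $B_k$ is a standard bubble of scale $\mu_k\to0$ concentrating at $\xi_0$. Then
\begin{equation}\label{nec}
n\ge10,\qquad\text{and}\qquad W_g(\xi_0)=0\ \text{ if }n\ge11.
\end{equation}
Dimensions $n\le6$ are excluded by \cite[Theorem 1.2]{PV2}. For $n\ge7$, \eqref{nec} follows from the relation
\[
\alpha_nu_0(\xi_0)\mu_k^{\frac{n-2}2}-\beta_n|W_g(\xi_0)|^2\mu_k^4=o\big(\mu_k^{\frac{n-2}2}+\mu_k^4\big),\qquad\alpha_n,\beta_n>0.
\]
This relation is derived in the proof of \cite[Theorem 1.2]{PV1} from Lemmas 5.3 and 5.4 there. Those lemmas are stated for an arbitrary solution $u_0$, and its minimality plays no role in the derivation.

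Now let $(u_k)$ be a blowing-up sequence of sign-changing solutions with $\lim E(u_k)<2S$. Struwe's decomposition \cite{St} contains at least one bubble. Sign-changing bubbles have energy at least $2S$, so there is exactly one bubble and it has constant sign. Up to a subsequence and a change of sign,
\[
u_k=u_0-B_k+o(1)\ \text{ in }H^1(M),\qquad\lim E(u_k)=S+E(u_0).
\]
Testing \eqref{Y} with $u_k^+$ gives $E(u_k^+)\ge E_1(g)$, so $u_0^+\not\equiv0$. In particular $E(u_0)\ge E_1(g)$, which recovers the bound $E_\pm\ge S+E_1$ of \cite{PV1}.

If $n\le9$, then $u_0$ cannot be positive, by \eqref{nec}. By the maximum principle it changes sign, and so $E(u_0)\ge E_2(g)$. This proves Theorem \ref{Th2}(i). With Sections \ref{S6} and \ref{S7}, it completes the proof of Theorem \ref{Th2}.

Finally, let $n\ge11$ and $g\in\mathcal B$. If $E_1(g)=S$, then $W_g\equiv0$ by \cite{Au}. Otherwise, a diagonal argument gives a sequence as above with $E(u_0)=E_1(g)<E_2(g)$. Then $u_0$ is positive, and $W_g$ has a zero by \eqref{nec}. This property passes to $C^2$-limits, which proves the ``only if'' part of Theorem \ref{Th1}(ii). \qed

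\end{document}
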